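\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\title{Equivariant harmonic maps of Hitchin representations need not be injective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\hin}{h_{\mathrm{in}}}
\newcommand{\hout}{h_{\mathrm{out}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
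\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq4$ and every sufficiently large genus we construct a closed Riemann surface and a Hitchin representation into $\PSL(n,\R)$ whose equivariant harmonic map is not injective. This disproves a conjecture of Sanders and shows that the theorem of Sampson and Schoen--Yau does not extend to higher rank. The examples come from a degeneration of the Hitchin section to a harmonic bundle with poles whose holonomy can be prescribed almost freely.
\end{abstract}

\section{Introduction}

This article is about the injectivity of the harmonic maps behind Hitchin's parametrisation of higher Teichm\"uller spaces. Let $Y$ be a closed Riemann surface of genus at least two and let $X=\SL(n,\R)/\SO(n)$. Every Hitchin representation $\rho\colon\pi_1(Y)\to\PSL(n,\R)$ has a unique equivariant harmonic map $f\colon\widetilde Y\to X$ (\cite{Corlette}, \cite{Hitchin}). For $n=2$ Sampson \cite{Sampson} and Schoen and Yau \cite{SchoenYau} proved that $f$ is a diffeomorphism. In \cite[Conjecture 5.3]{Sanders} Sanders conjectured that $f$ is an embedding in all ranks. We show that this is false for every $n\geq4$.

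Earlier results pointed in the opposite direction. Li proved that $f$ does not decrease the length of curves when it is conformal \cite{LiGAFA}. For cyclic Higgs bundles $f$ is an immersion that is nowhere tangent to a flat, by work of Dai and Li \cite{DaiLi} which Sagman and To\v{s}i\'c extended to most other groups \cite{SagmanTosic}. Bronstein, Davalo and Li proved embeddedness for certain families of cyclic Higgs bundles \cite{BDL}. Slegers showed that $f$ depends real analytically on $Y$ and $\rho$, and deduced that it is an immersion near the Fuchsian locus \cite{Slegers}.

The main result is Theorem \ref{thm:main}. It gives counterexamples in every large genus, with the two identified points as close together as we like. We do not settle the companion question of whether $f$ is always an immersion. That statement is asserted in \cite{Sanders} but is treated as an open conjecture in the later literature (\cite[Conjecture 9.3]{LiSurvey}, \cite{Slegers}).

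Like the counterexamples of Sagman and Smillie to Labourie's conjecture \cite{SagmanSmillie}, ours have large energy and large genus. The a priori estimates we use are due to Simpson, Mochizuki and Li. They show that a large eigenvalue of the Higgs field decouples up to an exponentially small error. We compute the leading term of this error (Proposition \ref{prop:asymptotics}), which resembles the one-soliton term of Cecotti and Vafa \cite{CecottiVafa}. We also show that its direction can be prescribed (Proposition \ref{prop:loops}).

\section{Statement of the results}

We begin with the language of harmonic metrics and the known estimates that we need.

\subsection{Harmonic metrics}

Let $E$ be a holomorphic vector bundle over a plane domain with a non-degenerate holomorphic symmetric bilinear form $\inner{\cdot}{\cdot}$. Let $\Phi\,dz$ be a Higgs field that is symmetric for this form. By a \emph{metric} we always mean a Hermitian metric $h(x,y)=\inner{x}{\bar y}$, where $x\mapsto\bar x$ is an antilinear involution. Real and imaginary parts of sections refer to this involution, so they depend on $h$. The Chern connection $\nabla$ is real and the adjoint of $\Phi$ is $\bar\Phi$. The metric is \emph{harmonic} if
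\[
\mathcal E(h)=[\nabla_z,\nabla_{\bar z}]+[\Phi,\bar\Phi]
\]
vanishes. In that case the real connections
\[
D_\theta=\nabla+2\re(e^{-i\theta}\Phi\,dz),\qquad\theta\in\R,
\]
are flat. The associated harmonic map sends $z$ to the inner product, up to scale, that $h_z$ induces on the real $D_0$-parallel sections. Adding a holomorphic scalar to $\Phi$ changes neither $\mathcal E(h)$ nor the harmonic map.

For two metrics we put $s=h'^{-1}h$ and let $\delta(h,h')$ be the logarithm of the largest eigenvalue of $s$. This is a distance, since the spectrum of $s$ is invariant under inversion. We write $\D$ for the unit disc.

\begin{lemma}\label{lem:facts}
\leavevmode
\begin{enumerate}[label=\roman*.,ref=\roman*]
\item\label{f:sub} If $h$ is harmonic then $\Delta\delta(h,h')\geq-C|\mathcal E(h')|_{h'}$ weakly. If $h'$ is harmonic too then $\tr s$ is subharmonic, and if it is constant then $s$ is parallel and commutes with $\Phi$ and $\bar\Phi$. This applies in particular to bounded $s$ on $\C$ or $\C^*$.
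\item\label{f:dir} The Dirichlet problem for harmonic metrics on a disc is uniquely solvable. A bounded harmonic metric extends smoothly over a puncture at which $\Phi$ is holomorphic.
\item\label{f:main} If $h$ is harmonic on $\D$, a bound for the eigenvalues of $\Phi$ gives a bound for $|\Phi|_h$ on $\frac12\D$.
\item\label{f:dec} Suppose moreover that the eigenvalues are $O(\lambda)$ and differ pairwise by at least $\lambda$, with $\lambda$ large. Then on $\frac12\D$ the metric $h$ is within $Ce^{-\kappa\lambda}$ of the metric that makes the $\inner{\cdot}{\cdot}$-orthonormal eigenvectors real. Here $\kappa>0$.
\item\label{f:reg} Bounds for $h$ in a holomorphic frame and for its curvature give interior $W^{2,q}$ bounds for $h$, for all $q<\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item \ref{f:sub} is \cite[Lemma 3.1]{Simpson88}. The inequality is stated there for $\log\tr s$, and applying it to high symmetric powers gives it for $\delta$. The first part of \ref{f:dir} is in \cite{Donaldson}. The second follows by comparing with the Dirichlet solution using \ref{f:sub}. Items \ref{f:main} and \ref{f:dec} are forms of Simpson's main estimate, see \cite[Section 2]{Mochizuki} and \cite[Section 3.2]{MochizukiSzabo}. Item \ref{f:reg} is elliptic regularity for the holomorphic frame in a unitary Coulomb gauge.
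\end{proof}

\subsection{The Hitchin section}

Let $E=\D\times\C^n$ with basis $e_1,\dots,e_n$ and form $\inner{e_j}{e_l}=\delta_{j+l,n+1}$. Let $\iota$ be coordinatewise complex conjugation on $E$, covering $z\mapsto\bar z$. The Fuchsian metric $h_F$ is the diagonal harmonic metric of the Higgs field $e_l\mapsto e_{l+1}$ for which $|e_l|^2$ is a constant multiple of $(1-|z|^2)^{n+1-2l}$.

\begin{definition}
A symmetric Higgs field $\Phi$ on $E$ is of \emph{Hitchin type} if it commutes with $\iota$ and $\Phi e_l\in e_{l+1}+\operatorname{span}(e_1,\dots,e_l)$ for $l<n$. A harmonic metric for $\Phi$ is \emph{admissible} if it is $\iota$-invariant and $|e_1|_h\leq|e_1|_{h_F}$.
\end{definition}

Two fields of Hitchin type with the same characteristic polynomial are conjugate by the unipotent triangular map $\Phi^le_1\mapsto\Phi'^le_1$. This map preserves $\inner{\cdot}{\cdot}$, because the numbers $\inner{\Phi^le_1}{e_1}$ depend only on the characteristic polynomial.

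\begin{lemma}\label{lem:bound}
Let $h$ be admissible. A bound for $(1-|z|)|\Phi|_{h_F}$ on a hyperbolic ball of radius one gives a bound for $\delta(h,h_F)$ at its centre.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:facts}.\ref{f:main} the vectors $(1-|z|)^l\Phi^le_1/|e_1|_{h_F}$, $0\leq l<n$, have bounded $h$-norm at the centre. They are obtained from an $h_F$-orthonormal basis by a triangular matrix with bounded inverse. Hence $h\leq Ch_F$.
\end{proof}

In particular, if Higgs fields of Hitchin type converge locally uniformly, then any admissible metrics for them subconverge smoothly to an admissible metric.

Let $\Gamma_g$ be the Fuchsian group that pairs the opposite sides of the regular $4g$-gon with angle sum $2\pi$, centred at $0$ and symmetric in the real axis. The next lemma lets us work on the disc.

\begin{lemma}\label{lem:closing}
Let $(\Phi_x)$ be a compact continuous family of Higgs fields of Hitchin type that are holomorphic near $\overline\D$. There are continuous families $(\Phi_x^g,h_x^g)$ of Higgs fields of Hitchin type and admissible metrics with the following properties. The harmonic map of $(\Phi^g_x,h^g_x)$ is equivariant for a Hitchin representation of $\Gamma_g$. As $g\to\infty$ we have $\Phi_x^g\to\Phi_x$ on compact subsets of $\D$, uniformly in $x$.
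\end{lemma}
\begin{proof}
Let $q_2,\dots,q_n$ be the coefficients of the characteristic polynomial of the trace-free part of $\Phi_x$. Form the Poincar\'e series $q_l^g\,dz^l=\sum_{\gamma\in\Gamma_g}\gamma^*(q_l\,dz^l)$. On a fixed compact set, and for large $g$, the sum $\sum_{\gamma\neq1}|\gamma'|^2$ is bounded by a constant times the Euclidean area of the complement of the $4g$-gon in $\D$. Hence $q_l^g\to q_l$.

Take the Higgs bundle in the Hitchin section of $\D/\Gamma_g$ with coefficients $q^g_l$ and lift it to $\D$ together with its harmonic metric. This metric is compatible with $\inner{\cdot}{\cdot}$ by \cite{Hitchin}. It satisfies $|e_1|_h\leq|e_1|_{h_F}$ by Li's domination theorem (\cite{LiGAFA}, see also \cite{LiMochizuki}). By uniqueness it is $\iota$-invariant, and by uniqueness and Lemma \ref{lem:bound} it is continuous in $x$. Finally apply the gauge transformation that takes Hitchin's normal form for $(q_l)$ to the trace-free part of $\Phi_x$, and restore the trace.
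\end{proof}

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $n\geq4$ and $\epsilon>0$. For every sufficiently large $g$ there is a Hitchin representation $\rho\colon\Gamma_g\to\PSL(n,\R)$ whose equivariant harmonic map $f\colon\D\to X$ satisfies
\[
f(z)=f(\bar z)\quad\text{for some non-real $z$ with }|z|<\epsilon.
\]
In particular $f$ is not an embedding.
\end{theorem}

\begin{remark}
The two points lie inside one fundamental domain, so the induced map $\D/\Gamma_g\to\rho(\Gamma_g)\backslash X$ is not injective either. The proof says nothing about $n=3$, about small genus, or about conformal harmonic maps.
\end{remark}

\section{Proof of the main result}

We use Higgs fields with one or two very large eigenvalues. Along a path on which these eigenvalues are imaginary, $f$ is very close to the harmonic map of the remaining summand $A$. This summand has poles, with local monodromies close to reflections. By winding many times around the poles we can prescribe the holonomy of $A$ for several values of $\theta$ at once. The displacement of $f$ in the other directions is exponentially small. It is a sum of contributions from the nearest zeros of the large eigenvalues, each transported by a different $D_\theta$. We steer these contributions so that they surround the origin and conclude with a degree argument.

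Write
\[
n=k+m,\qquad k=2r+1\geq3,\qquad m\in\{1,2\}.
\]
There will be $m$ large eigenvalues. We index them by a sign $\pm$, which takes only the value $+$ if $m=1$. We put $\theta^+=\theta$ and $\theta^-=\theta+\pi$. Let
\[
p(z)=\frac{1-2z^d}{2-z^d},
\]
let $B$ be the zero set of $p$ and let $B^+$ be its part in the open upper half-plane. We fix $d$ so large that $|B^+|\geq r(r+1)+8r+3$. Three large parameters $N$, $T$ and $g$ will be chosen, in this order.

\subsection{A harmonic bundle with flexible holonomy}

Let $A$ be the bundle on $\D\setminus B$ with frame $a_{-r},\dots,a_r$ and form $\inner{a_j}{a_l}=\delta_{j+l,0}$. Here $a_0$ is two-valued, in such a way that $\sqrt p\,a_0$ is single-valued. At $z=0$ we use the branch $\sqrt p>0$. Define
\[
\Phi_0a_{-1}=p^{-1/2}a_0,\qquad\Phi_0a_0=p^{-1/2}a_1,\qquad\Phi_0a_r=0,
\]
and $\Phi_0a_l=a_{l+1}$ for all other $l$. Let $\Pi$ be the projection onto $a_0$.

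\begin{lemma}
The field $\Phi_0$ has a diagonal harmonic metric $h_0$ such that the functions $|a_l|$ are positive and continuous on $\D$, have the symmetries of $|p|$, and are asymptotic at $\partial\D$ to those of the Fuchsian metric of rank $k$.
\end{lemma}
\begin{proof}
For $1\leq l\leq r$ let $\psi_l$ be the logarithm of the ratio of $|a_{-r}\wedge\dots\wedge a_{-r+l-1}|^2$ to its Fuchsian value, and let $\psi_0=0$. With $\lambda_l=4l(k-l)(1-|z|^2)^{-2}$ the equations are
\begin{align*}
-\Delta\psi_l&=\lambda_l(e^{\psi_{l-1}+\psi_{l+1}-2\psi_l}-1)\qquad(l<r),\\
-\Delta\psi_r&=\lambda_r(|p|^{-1}e^{\psi_{r-1}-\psi_r}-1).
\end{align*}
This system is cooperative and $\psi_l=0$ is a subsolution. The Green potential $G$ of $\lambda_r(|p|^{-1}-1)$ is continuous and vanishes on $\partial\D$, and $\psi_1=\dots=\psi_r=G$ is a supersolution. Monotone iteration on an exhaustion by concentric discs gives a symmetric solution with $0\leq\psi_l\leq G$. It is continuous at $B$ because $|p|^{-1}\in L^{3/2}$.
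\end{proof}

Let $\A$ be the real fibre of $(A,h_0)$ at $0$. It is the orthogonal sum of the space $\A^\circ$ of vectors with real coordinates in the frame $(a_l)$ and the space $\A^\bullet$ of vectors with imaginary coordinates. Their dimensions are $r+1$ and $r$. The real isometries $U_\theta a_l=e^{-il\theta}a_l$ satisfy $D_\theta=U_\theta D_0U_\theta^{-1}$. With $J=U_\pi$, the form $\mathsf b(x,y)=\inner{Jx}{y}$ is $D_0$-parallel.

On a double cover branched at $b\in B$ the form $\Phi_0\,dz$ is holomorphic and $h_0$ is smooth. The deck transformation acts on the fibre over $b$ by $1-2\Pi$. Let $\xi_b\in\A$ be the $D_0$-transport of $a_0$ from $b$ to $0$ along the radius. Then $\mathsf b(\xi_b,\xi_b)=1$, and the monodromy of the radial loop around $b$ is the reflection $1-2\Pi_b$, where $\Pi_b=\mathsf b(\cdot,\xi_b)\xi_b$. For $b\in B^+$ let $\mathcal P_b$ be the set of conjugates of $\Pi_b$ under the group generated by the reflections at the points of $B^+$.

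\begin{lemma}\label{lem:span}
Each $\mathcal P_b$ spans the space $\mathfrak s$ of $\mathsf b$-self-adjoint endomorphisms of $\A$.
\end{lemma}
\begin{proof}
First let $b$ be the positive zero of $p$. Along $[0,b)$ the frame $a_l/|a_l|$ is $\nabla$-parallel by symmetry, and $\Phi_0+\bar\Phi_0$ is tridiagonal with positive entries next to the diagonal. So all coordinates $x_l$ of $\xi_b$ in this frame are positive. By rotational symmetry $\xi_{e^{i\vartheta}b}=U_{-\vartheta}\xi_b$. Therefore any $k$ of these vectors are independent, by Vandermonde's determinant. Moreover, for every $b\in B$,
\[
\mathsf b(\xi_b,\xi_{e^{i\vartheta}b})=\sum_{|l|\leq r}(-1)^lx_l^2e^{il\vartheta},
\]
and the right hand side takes each value at most $2r$ times on the circle.

Now fix $b\in B^+$ and put $\xi=\xi_b$. Since $|B^+|\geq8r+1$, we can choose a basis $\zeta_1,\dots,\zeta_k$ among the vectors of $B^+$ with $\mathsf b(\xi,\zeta_l)\notin\{0,\pm2^{-1/2}\}$. The orbit of $\xi$ contains the vectors $\xi_l'=\xi-2\mathsf b(\xi,\zeta_l)\zeta_l$, so it spans $\A$. Also $\mathsf b(\xi,\xi'_l)\neq0$.

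Let $Q$ be a symmetric bilinear form with $Q(x,x)=0$ for all $x$ in the orbit. Reflecting $\xi'_l$ in $\xi$ gives $\mathsf b(\xi,\xi_l')Q(\xi,\xi_l')=0$. Hence $Q(\xi,\zeta_l)=0$ for all $l$, so $\xi\in\ker Q$. The same holds for every vector of the orbit, and thus $Q=0$. This is the dual form of the statement.
\end{proof}

Let $I=\{0,\dots,m(r+1)\}$. Choose distinct points $b',b'',\beta_1,\dots,\beta_{r(r+1)}$ and $b_j$, $j\in I$, in $B^+$, with the $b_j$ in anticlockwise order. We call the $b_j$ the \emph{sources}. Fix angles $0<\theta_0<\dots<\theta_{m(r+1)}<\pi$. For an integer $N\geq2$ and $c\in\R^{r(r+1)}$ with $|c|\leq1$ put
\[
\alpha_0(z)=\frac{i}{8\pi N}\Big(\frac1{z-b'}+\frac i{z-b''}+\sum_l\frac{c_l}{z-\beta_l}\Big),\qquad\alpha(z)=\alpha_0(z)+\overline{\alpha_0(\bar z)},
\]
and
\[
\Phi_\alpha=\Phi_0+\alpha\big(\Pi+\tfrac1m\big).
\]
Note that $\alpha$ is regular at the sources. Let $\mathcal H(N,c)$ be the set of harmonic metrics for $\Phi_\alpha$ on $\D\setminus B$ at bounded distance from $h_0$.

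\begin{lemma}\label{lem:close}
Every $h_A\in\mathcal H(N,c)$ satisfies $\delta(h_A,h_0)\leq C/N$, with $C$ independent of $N$, $c$ and $h_A$.
\end{lemma}
\begin{proof}
Let $s=h_0^{-1}h_A$. Take points tending to $\partial\D$ along which $\tr s$ tends to its upper limit at the boundary. Move them to $0$ by M\"obius transformations and pass to a limit. We obtain the Fuchsian metric and a second harmonic metric for a principal nilpotent Higgs field, with $\tr s$ maximal at $0$. By Lemma \ref{lem:facts}.\ref{f:sub} the limit of $s$ is scalar, and so it equals $1$. Hence $\delta(h_A,h_0)\to0$ at $\partial\D$.

For the field $\Phi_\alpha$ we have
\[
|\mathcal E(h_0)|\leq C|\alpha||\Phi_0|\leq CN^{-1}|p|^{-3/2}(1-|z|)^{-1},
\]
which has Green potential $O(1/N)$. The maximum principle concludes the proof.
\end{proof}

Thus $h_A\to h_0$ smoothly as $N\to\infty$, both away from $B$ and on double covers near the sources.

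\begin{proposition}\label{prop:loops}
There are a closed ball $\mathcal B\subset\R^{r(r+1)}$ centred at $0$, a continuous map $H\colon\mathcal B\times\R\to\GL(\A)$ and loops $\gamma_N$ based at $0$ and running in the upper half of $\D\setminus B$ with the following properties.
\begin{enumerate}[label=\roman*.,ref=\roman*]
\item For $h_A\in\mathcal H(N,c)$ the $D_\theta$-holonomy of $\gamma_N$ tends to $H(c,\theta)$ as $N\to\infty$, uniformly in $c$, $\theta$ and $h_A$.
\item Let $F_0(c)$ be the bilinear form $\inner{H(c,0)x}{H(c,0)y}$ on $\A^\bullet\times\A^\circ$. Then $F_0(0)=0$ and $F_0$ is a diffeomorphism from $\mathcal B$ onto a neighbourhood of zero.
\item Let $\eta_j(c)\in(\A^\circ)^m$ have the components
\[
\pr_{\A^\circ}\big(H(c,0)^{\mathsf T}H(c,\theta_j^\pm)U_{\theta_j^\pm}\xi_{b_j}\big).
\]
Then the $\eta_j(0)$, $j\in I$, are the vertices of a regular simplex centred at the origin, and $\inner{\eta_{j'}(0)}{\eta_j(c)}<0$ for all $j'\neq j$ and $c\in\mathcal B$.
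\end{enumerate}
\end{proposition}
\begin{proof}
Let $b\in B^+$ be a pole of $\alpha$ and let $c_b\in\{1,i,c_l\}$ be its coefficient. The harmonic bundle $(A,e^{-i\theta}(\Phi_0+\alpha\Pi),h_A)$ is tame at $b$. Its parabolic structure has a graded piece of rank $k-1$ with weight $0$ and zero residue, and a piece of rank one with weight $\frac12$. In Simpson's correspondence \cite[Theorem 7 and the table on p.~720]{Simpson90} the graded pieces of the residue and of the monodromy have the same nilpotent parts, and weight $0$ with residue $0$ corresponds to the eigenvalue $1$. So the monodromy is the identity on a hyperplane. The remaining eigenvalue is the determinant, which is $-\exp(\re(e^{-i\theta}c_b)/2N)$. Including the scalar $\alpha/m$, we find that the square of any conjugate of the loop around $b$ has $D_\theta$-holonomy
\[
\exp\big(N^{-1}\re(e^{-i\theta}c_b)(\Pi_N+\tfrac1m)\big),
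\]
where $\Pi_N$ is a spectral projection of rank one. By Lemma \ref{lem:close}, $\Pi_N\to U_\theta\Pi'U_\theta^{-1}$ for the corresponding $\Pi'\in\mathcal P_b$. Traversing the loop $2\lfloor tN\rfloor$ times therefore gives, in the limit, the conjugate by $U_\theta$ of
\begin{equation}\label{eq:gen}
\exp\big(t\re(e^{-i\theta}c_b)(\Pi'+\tfrac1m)\big).
\end{equation}

Let $\mathcal G$ be the group of functions of $\theta$ generated by the elements \eqref{eq:gen} with $b\in\{b',b''\}$ and $t\in\R$. By Lemma \ref{lem:span} the infinitesimal generators span $\cos\theta\,\mathfrak s+\sin\theta\,\mathfrak s$. We have $[\mathfrak s,\mathfrak s]=\mathfrak{so}(\mathsf b)$ and $[\mathfrak s,\mathfrak{so}(\mathsf b)]=\mathfrak s\cap\mathfrak{sl}(\A)$. So the Lie algebra they generate contains $\mathfrak{so}(\mathsf b)$ times any homogeneous polynomial in $(\cos\theta,\sin\theta)$ of even degree at least two. It also contains $\mathfrak s\cap\mathfrak{sl}(\A)$ times any such polynomial of odd degree at least three. The angles $0,\theta_0,\theta_1,\dots$ are distinct modulo $\pi$. Hence the values of an element of $\mathcal G$ at these angles can be prescribed arbitrarily in $\SL(\A)$.

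Every $G\in\mathcal G$ satisfies $G(\theta+\pi)=JG(\theta)^{-\mathsf T}J$, because the generators do. Therefore
\[
U_{\theta+\pi}G(\theta+\pi)\xi_b=U_\theta G(\theta)^{-\mathsf T}J\xi_b.
\]
As $G(\theta)$ ranges over $\SL(\A)$, the pair formed by $U_\theta G(\theta)\xi_b$ and this vector ranges over all pairs with inner product one. Since $\A^\bullet\neq0$, the projection of the pair to $(\A^\circ)^2$ is arbitrary. So there is a $G\in\mathcal G$ with $G(0)=1$ such that the vectors $(\pr_{\A^\circ}U_{\theta_j^\pm}G(\theta_j^\pm)\xi_{b_j})_\pm$ form a regular simplex centred at the origin of $(\A^\circ)^m$.

Let $\Pi_l''$ be the orthogonal projections onto the vectors $x+y$, where $x$ and $y$ run through orthonormal bases of $\A^\bullet$ and $\A^\circ$. Choose $G_l\in\mathcal G$ with $G_l(0)\Pi_{\beta_l}G_l(0)^{-1}=\Pi_l''$ and put
\[
H(c,\theta)=U_\theta\,G(\theta)\prod_l\Big(G_l(\theta)\exp\big(c_l\cos\theta\,(\Pi_{\beta_l}+\tfrac1m)\big)G_l(\theta)^{-1}\Big)U_\theta^{-1}.
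\]
Up to the conjugation by $U_\theta$ this is a word in the elements \eqref{eq:gen}, with $t=1$ at the points $\beta_l$. Replacing each letter by its loop gives $\gamma_N$, which does not depend on $c$. The derivative of $F_0$ at $0$ sends $c$ to the off-diagonal block of $2\sum c_l\Pi_l''$, so it is invertible. It remains to take $\mathcal B$ small.
\end{proof}

\subsection{Straightening the loops}

We now find a flat metric in which the long loop $\gamma_N$ becomes part of several straight segments. Let $\gamma_N'$ be $\gamma_N$ followed by the segment from $0$ to $i/N$.

\begin{proposition}\label{prop:flat}
For every $N$ there are a real polynomial $P$, a number $\ell>1$ and a compact set $K\subset\D$ containing $0$ such that
\[
w=\int_0^z(pe^P)^{1/m}\,dz
\]
maps $K$ homeomorphically onto the closed $1$-neighbourhood of $[0,i\ell]$, and the following hold.
\begin{enumerate}[label=\roman*.]
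\item $K\cap B$ is the set of sources, $w(b_j)=i\ell+e^{i\theta_j}$ and $w(i/N)=i\ell$.
\item The preimage $L$ of $[0,i\ell]$ is homotopic in $\D\setminus B$ to $\gamma_N'$. The preimage $L_j$ of $[w(b_j),i\ell]$ is homotopic to the radius from $b_j$ to $0$ followed by $\gamma_N'$.
\item There are real polynomials $P_j$ with $\frac1m\int_0^{b_{j'}}P_j\,dw=-\delta_{jj'}e^{i\theta_j}$, where the integrals are taken in $K$.
\end{enumerate}
\end{proposition}
\begin{proof}
Thicken the union of the segments from $i/N$ to $0$ and to the $b_j$ to a Jordan domain in the upper half of $\D\setminus B$. We arrange that $0$ and the $b_j$ are boundary points, that the boundary is straight near the $b_j$, and that it is real near $0$. Now push the point $i/N$ around $\gamma_N$, rebased at $i/N$, by an isotopy with compact support in the upper half of $\D\setminus B$. In the resulting domain $\Omega_0$ the arcs from $0$ and from the $b_j$ to $i/N$ lie in the required homotopy classes.

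Let $Z=[1,\infty)$ if $m=1$. If $m=2$ add to $Z$ a small triangle $|\im x|\leq\re x-1\leq\epsilon_0$. Let $S_\ell$ be the upper half-plane minus the sets $i\ell+e^{i\theta_j}Z$. Its interior angle at $w_j=i\ell+e^{i\theta_j}$ is $\pi(1+1/m)$. The points $0,w_0,w_1,\dots$ cut its boundary into $q=|I|+1$ arcs. Their harmonic measures at $i\ell$ stay bounded away from zero as $\ell\to\infty$.

We can reproduce these harmonic measures by slitting $\Omega_0$. Identify $(\Omega_0,i/N)$ conformally with $(\D,0)$, so that the points $0,b_0,b_1,\dots$ cut the circle into $q$ arcs. For $x$ in the standard simplex of $\R^q$, slit the disc radially from the midpoint of the $l$-th arc down to radius $\epsilon_1^{x_l}$. The harmonic measures of the arcs, each taken together with its slit, define a continuous map from the simplex to itself. By Beurling's estimate its $l$-th coordinate is $O(\epsilon_1^{1/2q})$ on the face $x_l=0$. By a degree argument its image contains any given compact part of the open simplex once $\epsilon_1$ is small.

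So for every large $\ell$ there are a slit domain $\Omega\subset\Omega_0$ and a conformal map $w\colon\Omega\to S_\ell$ with $w(i/N)=i\ell$, $w(0)=0$ and $w(b_j)=w_j$. By reflection $(w-w_j)^{m/(m+1)}$ is conformal near $b_j$, so $(dw/dz)^m$ has a simple zero there. The real boundary intervals on either side of $0$ have harmonic measure bounded below independently of $\ell$. Hence for large $\ell$ their images cover $[-2,2]$, and $w$ extends across them by reflection.

Let $K$ be the preimage of the closed $1$-neighbourhood of $[0,i\ell]$. The union of $K$ and its mirror image is a closed Jordan region. Near this region $(dw/dz)^m/p$ is holomorphic and has no zeros. By Runge's theorem its logarithm can be approximated by a real polynomial $P$.

The derivative of the values $w(i/N)$ and $w(b_j)$ with respect to $P$ is given by the integrals $\frac1m\int\dot P\,dw$. It is surjective. Indeed, by Mergelyan's theorem a real polynomial can approximate a complex bump function on any edge of the tree $L\cup\bigcup L_j$, extended by reflection. This gives item iii. It also lets us correct the approximation so that these values do not change. The new $w$ is then the old one composed with a conformal map close to the identity that fixes $0$, $i/N$ and the $b_j$. So the other properties persist.
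\end{proof}

\subsection{The large eigenvalue limit}

Fix $N$. From now on the constants $C$ and $\kappa>0$ may depend on $N$ but not on $T$. Let $\Sigma=\{t\in[0,1]^I\mid\sum t_j=1\}$. For $(c,t)\in\mathcal B\times\Sigma$ and large $T$ put
\[
\mu=T^mp\exp\Big(P+T^{-1/2}\sum_jt_jP_j\Big),\qquad w=T^{-1}\int_0^z\mu^{1/m}\,dz.
\]
This $w$ converges to the one in Proposition \ref{prop:flat}. We again write $L$ for the path $w^{-1}[0,i\ell]$ and we call its endpoint $z_*$. Then $z_*\to i/N$ and
\begin{equation}\label{eq:dist}
|w(b_j)-i\ell|=1-T^{-1/2}t_j+O(T^{-1}).
\end{equation}
On $E_c=\operatorname{span}(e_{r+1},\dots,e_{n-r})$ let
\[
\Phi_c=\begin{pmatrix}\mu/2&\mu^2/4-\mu\alpha\\1&\mu/2\end{pmatrix}\quad\text{or}\quad\Phi_c=\begin{pmatrix}0&\mu/2&-\mu\alpha\\1&0&\mu/2\\0&1&0\end{pmatrix}
\]
according as $m=1$ or $m=2$. Its characteristic polynomial is $Q(\lambda)=\lambda^{m+1}-\mu\lambda+\mu\alpha$. Let $\Phi$ be the $n\times n$ matrix with middle block $\Phi_c$, ones on the subdiagonal and zeros elsewhere. It is of Hitchin type and holomorphic near $\overline\D$. Let $h$ be any admissible metric for $\Phi$.

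We first split off the large eigenvalues. Put
\[
\omega=T^{-m/(m+1)},\qquad\Lambda=|p|^{-1/2}(1-|z|)^{-1}+|\alpha|,\qquad\varepsilon=\Lambda|\mu|^{-1/m}.
\]
If the constant $M$ is large then $\varepsilon$ is small on
\[
\D_T=\{|p|\geq M\omega,\ |z|\leq1-M/T\}.
\]
There $Q$ has a small root $\alpha+O(\varepsilon\Lambda)$ and large roots $\pm\mu^{1/m}-\alpha/m+O(\varepsilon\Lambda)$. A unit eigenvector $x$ of $\Phi_c$ with eigenvalue $\lambda$ satisfies $\inner{x}{e_{r+1}}^2=1/Q'(\lambda)$. So with $\tau=i(\mu/p)^{1/2}$ we can normalise the small and the large unit eigenvectors $a_0$ and $v^0_\pm$ by
\begin{equation}\label{eq:norm}
\inner{a_0}{\tau e_{r+1}}=\frac{1+O(\varepsilon)}{\sqrt p},\qquad\inner{v^0_\pm}{\tau e_{r+1}}=\frac{i+O(\varepsilon)}{\sqrt{mp}}.
\end{equation}
For $1\leq l\leq r$ put $a_{-l}=\tau e_{r+1-l}$ and $a_l=\tau^{-1}e_{n-r+l}$. This identifies the orthogonal complement of the $v^0_\pm$ with $A$.

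We measure norms with $h_0\oplus1$. Then $\Phi$ is the diagonal matrix of the large roots plus a term of size $O(\Lambda)$, and its $A$-block is $\Phi_0+\alpha\Pi+O(\varepsilon\Lambda)$. So its spectral projections $\pi_l$ differ by $O(\varepsilon)$ from the projections $\pi_l^0$ onto $A$ and the $v_\pm^0$. Let $\Theta=\sum\pi_l\pi_l^0$. The map $\Theta(\Theta^{\mathsf T}\Theta)^{-1/2}=1+O(\varepsilon)$ is holomorphic, preserves $\inner{\cdot}{\cdot}$ and intertwines $\pi_l^0$ with $\pi_l$. We move our frame by this map and call the result $(a_l,v_\pm)$. Over $\D_T$ we now have $E=A\oplus\bigoplus_\pm\C v_\pm$ and
\begin{equation}\label{eq:split}
\Phi+\frac\alpha m=\Phi_A\oplus\bigoplus_\pm\nu_\pm,\qquad\Phi_A=\Phi_\alpha+O(\varepsilon\Lambda),\qquad\nu_\pm=\pm\mu^{1/m}+O(\varepsilon\Lambda).
\end{equation}

We compare $h$ with two metrics. On $\D_T$ let $\hout=h_0\oplus1$ in the splitting \eqref{eq:split}. On fixed small discs around the points of $B$ choose any harmonic metric $h_c$ for $\Phi_c$. Let $\hin$ be the orthogonal sum of $h_c$ and the metric $h_0$ on the span of the unmoved vectors $a_l$, $l\neq0$.

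\begin{lemma}\label{lem:compare}
We have $\delta(h,\hout)\leq C$ on $\D_T$ and $\delta(h,\hin)\leq C$ on $\{|p|\leq\omega^{0.9}\}$.
\end{lemma}
\begin{proof}
Near the circle $|z|=1-M/T$ the matrices of $\Phi/T$, $h_F$ and $\hout$ are bounded in the frame $T^{(n+1)/2-l}e_l$. By Lemma \ref{lem:bound}, $\delta(h,\hout)\leq C$ on this circle.

By \eqref{eq:split} we have $|\mathcal E(\hout)|\leq C(|\alpha||\Phi_0|+\varepsilon\Lambda^2)$. The first term has a bounded Green potential. The second is at most a constant times the Laplacian of
\[
T^{-1}\big(|p|^{-1-1/m}+(1-|z|^2)^{-1}\big),
\]
which is bounded on $\D_T$. So $\delta(h,\hout)$ differs from a subharmonic function by a bounded amount. Let $\mathcal M_1$ and $\mathcal M_2$ be its maxima on $|p|=\omega^{0.9}$ and on $|p|=\omega^{0.95}$. Comparison with a multiple of $\log|p|$ gives
\begin{equation}\label{eq:outer}
\mathcal M_1\leq C+\tfrac{18}{19}\mathcal M_2.
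\end{equation}

Next we consider $\hin$. By Lemma \ref{lem:facts}.\ref{f:dec} we have $\delta(\hin,\hout)\leq C$ where $|p|\geq M\omega$. Where $|p|\leq M\omega$ we use the coordinate $p/\omega$ and the frame $\omega^{l-m/2}e_{r+1+l}$, $0\leq l\leq m$. In these the Higgs field $\Phi_c\,dz$ is bounded and $h_c$ is bounded on the boundary circles. So $h_c$ is bounded inside, by Lemma \ref{lem:facts}.\ref{f:sub}. It follows that
\begin{equation}\label{eq:inner}
|\Phi-\Phi_c|_{\hin}\leq C(|p|+\omega)^{-1/2},\qquad|\Phi_c|_{\hin}\leq CT(|p|+\omega)^{1/m}.
\end{equation}
Hence $|\mathcal E(\hin)|\leq C(|p|^{-1}+T(|p|+\omega)^{1/m-1/2})$. The Green potential of this function on $\{|p|\leq\omega^{0.9}\}$ is $O(\omega^{1/4})$. So $\delta(h,\hin)\leq\mathcal M_1+C$ on this set, and in particular $\mathcal M_2\leq\mathcal M_1+C$. Together with \eqref{eq:outer} this bounds $\mathcal M_1$ and $\mathcal M_2$, and both statements follow.
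\end{proof}

From here on $\Phi$ denotes the field $\Phi+\alpha/m$ of \eqref{eq:split}. The failure of the splitting \eqref{eq:split} to be $h$-orthogonal is measured by
\[
W_\pm=\im v_\pm.
\]
We omit the sign when possible. Since $\inner vv=1$ we have $W\perp\re v$. Let $\Psi=\Phi-\nu$. From $\nabla_{\bar z}v=0$, $\Psi v=0$ and $\mathcal E(h)=0$ we get $\nabla_{\bar z}\nabla_zv=\Psi\bar\Psi v$. So $v$ satisfies an equation with real coefficients, and taking imaginary parts gives
\begin{equation}\label{eq:W}
\Delta_\nabla W=2(\Psi\bar\Psi+\bar\Psi\Psi)W.
\end{equation}

\begin{lemma}\label{lem:decay}
On a fixed compact subset of $\D$, and for $|p|\geq2M\omega$, the derivatives of order $l$ of the matrix of $h$ in the frame $(a_j,v_\pm)$ are $O(|p|^{-l})$, and
\[
|p|^l|\nabla^lW_\pm|\leq C_l\exp(-\kappa T|p|^{1+1/m}).
\]
Along any sequence with $T\to\infty$ and $(c,t)$ convergent, $h$ subconverges smoothly on $\D\setminus B$ to $h_A\oplus1$, where $h_A\in\mathcal H(N,c)$ for the limiting value of $c$.
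\end{lemma}
\begin{proof}
The distance from $W$ to the line $\C v$ is at least $|W|/\sqrt2$. By \eqref{eq:split} and Lemma \ref{lem:compare} this gives $|\Psi W|\geq\kappa|\nu||W|$. So \eqref{eq:W} yields $\Delta|W|^2\geq\kappa|\nu|^2|W|^2$. As $W$ is bounded, the maximum principle on discs of radius comparable to $|p|$ gives the estimate for $l=0$.

The curvature of $h$ is $-[\Phi_A,\bar\Phi_A]$ plus terms that are polynomial in the entries of $\Phi$ and contain a factor $W_\pm$. So it is $O(|p|^{-2})$. Rescale the same discs to unit size. Lemma \ref{lem:facts}.\ref{f:reg} and alternating elliptic estimates for \eqref{eq:W} and for $\mathcal E(h)=0$ bound all derivatives, because powers of $|p\nu|$ are absorbed by the exponential. In the limit the $v_\pm$ are real, which gives the last statement.
\end{proof}

\subsection{The exponentially small term}

Let $\varrho_j$ be the distance to $b_j$ in the flat metric $|dw|$. Let $\varphi_j=K_0(2T\varrho_j)$, where $K_0$ is the modified Bessel function.

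\begin{proposition}\label{prop:asymptotics}
Consider a convergent sequence as in Lemma \ref{lem:decay}. After passing to a subsequence there are continuous sections $\sigma_j^\pm$ of $A$, defined near $L$, such that uniformly near $L$
\[
W_\pm=\sum_{j\in I}\varphi_j\,(\sigma_j^\pm+o(1))+O(e^{-2T(1+\kappa)}).
\]
The value $\sigma_j^\pm(i/N)$ is the transport of $c_0a_0$ from $b_j$ along $L_j$ by the connection $D_{\theta_j^\pm}$ of $(A,\Phi_\alpha,h_A)$. Here $c_0\neq0$ is a real constant that depends only on $m$.
\end{proposition}

After changing the signs of the $v_\pm$ if necessary, we may assume that $c_0>0$.

\begin{proof}
\emph{Step 1: the model at a source.} Rescale around $b_j$ by $x=p/\omega$, as in the proof of Lemma \ref{lem:compare}. Since $\alpha$ is regular at $b_j$, \eqref{eq:inner} shows that the Higgs field converges to $0\oplus\Phi_\infty$. Here $\Phi_\infty$ acts on $E_c$ and, after a linear change of $x$, has characteristic polynomial $\lambda(\lambda^m-x)$. By Lemma \ref{lem:facts}.\ref{f:sub} and \ref{lem:facts}.\ref{f:dec} it has only one harmonic metric on $\C$, which is the limit of $h_c$.

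Up to a scalar, $\Phi_\infty$ is the $m$-th symmetric power of the rank two field with eigenvalues $\pm x^{1/m}/2$. So this metric is the symmetric power of the rotationally symmetric rank two solution (compare \cite{MSWW}). That solution has the unit eigenvectors
\[
\cosh u\,y_1+i\sinh u\,y_2\quad\text{and}\quad\cosh u\,y_2-i\sinh u\,y_1
\]
in a real orthonormal frame $y_1,y_2$. The function $u$ is a positive radial solution of $\Delta u=\sinh4u$ in the metric $|x|^{1/m}|dx|$. It decays exponentially, so at distance $R$ it is asymptotic to a positive multiple of $K_0(2R)$. Thus in the model
\begin{equation}\label{eq:model}
W_\pm=\lambda(R)K_0(2R)\,\hat a,\qquad\lim_{R\to\infty}\lambda(R)=c_0\neq0.
\end{equation}
Here $\hat a$ is the real unit vector of $E_c$ that is orthogonal to the $\re v_\pm$ and close to $a_0$. The function $\lambda$ is the same for all sources and for both signs. Indeed, the ratio of the two quantities in \eqref{eq:norm} is preserved by rescaling and by continuation around $x=0$, which for $m=2$ exchanges the large eigenvalues.

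By Lemma \ref{lem:compare} any limit of $h$ is at bounded distance from the limit of $\hin$. By Lemma \ref{lem:facts}.\ref{f:sub} the endomorphism relating them commutes with the Higgs field and its adjoint. So it preserves the sum of their images, which is $E_c$. Hence the limit of $h$ splits as well and restricts to the model metric on $E_c$.

We fix $R=R(T)\to\infty$ so slowly that on the circles $T\varrho_j=R$ the section $W_\pm/\varphi_j$ differs from its model by at most $1/R$, together with two angular derivatives.

\emph{Step 2: an approximate solution.} We work in the flat coordinate $w$ and put $\varrho=\min\varrho_j$. Let $\chi_j$ be a cut-off function that vanishes near the sources other than $b_j$ and equals one outside small neighbourhoods of them. The sources correspond to extreme points of the convex set $w(K)$. So $K$ has a neighbourhood $\mathcal N$ in which every point of the support of $\chi_j$ is joined to $b_j$ by a straight segment that stays away from the rest of $B$. This segment realises $\varrho_j$, since geodesics of a holomorphic quadratic differential on a disc are unique minimisers. Thus $\Delta\varphi_j=4T^2\varphi_j$ there. We work on $\mathcal N_T=\mathcal N\cap\{T\varrho\geq R\}$.

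Let $V$ be the real subbundle orthogonal to the $\re v_\pm$, with the induced connection $\nabla^V$. Put $S=T\pm(\Phi_A-\nu_\pm)$ on $A$, extended by zero, and let $\mathcal S=\pr_V(S+\bar S)$. Since $W\perp\re v$ we can rewrite \eqref{eq:W} as
\[
\Delta_\nabla W=\mathcal VW,\qquad\mathcal V=2(\Psi\bar\Psi+\bar\Psi\Psi)+4T^2\re v\otimes\re v.
\]
On $\mathcal N$ the distance $\varrho$ is comparable to $|p|^{1+1/m}$ and $\alpha$ is bounded. By \eqref{eq:split} and Lemma \ref{lem:decay} we have $|S|\leq C\varrho^{-3/4}$, and the curvature of $\nabla^V$ is $O(\varrho^{-3/2}+T^2e^{-\kappa T\varrho})$. Both bounds persist when $\varrho\nabla$ is applied a fixed number of times. Also $|\nabla\re v|=|\nabla W|\leq C\varrho^{-1}e^{-\kappa T\varrho}$. Using $T^2e^{-\kappa T\varrho}\leq C\varrho^{-2}$ we find
\begin{align}
\mathcal V&\geq V_0:=4T^2-C(T\varrho^{-3/4}+\varrho^{-2})>0,\label{eq:V0}\\
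\mathcal Vx&=4T^2x-4T\mathcal Sx+O(\varrho^{-2}|x|)\qquad(x\in V).\label{eq:V1}
\end{align}

Let $\hat\sigma_j$ be the section of $V$ that equals $\pr_VW/\varphi_j$ on $T\varrho_j=R$ and solves
\begin{equation}\label{eq:transport}
\nabla^V_{\partial/\partial\varrho_j}\hat\sigma_j=\mathcal S\hat\sigma_j
\end{equation}
along the straight segments from $b_j$. Differentiating \eqref{eq:transport} with respect to the polar angle $\vartheta$ produces angular derivatives of $\mathcal S$ and of $\varrho_j$ times the curvature. Their radial integrals are $O(\varrho_j^{1/4})+o(1)$. In the model $\hat a$ is $\nabla^V$-parallel. So Gronwall's lemma gives
\begin{equation}\label{eq:sigma}
\big||\hat\sigma_j|-|c_0|\big|+|\nabla^V_\vartheta\hat\sigma_j|\leq C\varrho_j^{1/4}+o(1),\qquad|\nabla^l\hat\sigma_j|\leq C\varrho_j^{-l}\quad(l\leq2).
\end{equation}

Put $\widehat W=\sum\chi_j\varphi_j\hat\sigma_j$. The radial logarithmic derivative of $\varphi_j$ is $-2T+O(1/\varrho_j)$. By \eqref{eq:V1} and \eqref{eq:transport} the terms of order $T$ cancel, and
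\begin{equation}\label{eq:error}
|(\Delta_\nabla-\mathcal V)\widehat W|\leq C\sum_j\chi_j\varrho_j^{-2}\varphi_j.
\end{equation}
The derivatives of $\chi_j$ are harmless. They are supported near another source $b_{j'}$, where $\chi_{j'}=1$ and $\varphi_j\leq e^{-\kappa T}\varphi_{j'}$.

\emph{Step 3: barriers.} Let
\[
\beta(\varrho)=\Big(\frac2R-\frac1{T\varrho}\Big)\exp(C_1\varrho^{1/4}).
\]
For $T\varrho\geq R$ we have $\beta'>0$ and $\beta''+\beta'/\varrho\leq T\beta'$. Moreover $\varphi_j'\leq-2T\varphi_j$. So if $C_1$ is large enough, then on the support of $\chi_j$
\[
(\Delta-V_0)\big(\varphi_j\beta(\varrho_j)\big)\leq\varphi_j\big(-3T\beta'+C(T\varrho_j^{-3/4}+\varrho_j^{-2})\beta\big)\leq-2\varrho_j^{-2}\varphi_j.
\]
The flat distance from $L$ to $\partial\mathcal N$ is larger than one, uniformly for large $T$. Hence there is a smooth function $\psi$ that vanishes on $\partial\mathcal N$, is constant near each source, satisfies $|\nabla\psi|\leq1-\kappa$ and exceeds $1+\kappa$ near $L$. For large $T$ we have $(\Delta-V_0)e^{-2T\psi}\leq0$.

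On $\partial\mathcal N$ the section $W-\widehat W$ is bounded, and on $T\varrho_j=R$ it is $O(\varphi_j/R)$. Kato's inequality, \eqref{eq:V0}, \eqref{eq:error} and the maximum principle give
\[
|W-\widehat W|\leq C\sum_j\chi_j\varphi_j\beta(\varrho_j)+Ce^{-2T\psi}\leq\frac CR\sum_j\varphi_j+Ce^{-2T\psi}.
\]
By \eqref{eq:sigma} the $\hat\sigma_j$ subconverge away from the sources to sections $\sigma_j$. This proves the expansion.

\emph{Step 4: identification of the limit.} On $L_j$ we have $dw/d\varrho_j=-e^{i\theta_j}$, and $S\to\pm\Phi_\alpha$. So in the limit \eqref{eq:transport} says that $\sigma_j^\pm$ is $D_{\theta_j^\pm}$-parallel along $L_j$. It remains to find its value at $b_j$.

Take any sequence of circles $\varrho_j=\varrho^{(T)}$ with $R/T\leq\varrho^{(T)}\to0$ and rescale them to unit size. By Lemma \ref{lem:decay} the metrics $h$ subconverge to a flat metric on $\C^*$ that is bounded in the frame $(a_l,v_\pm)$. By Lemma \ref{lem:facts}.\ref{f:sub} this frame is parallel. By \eqref{eq:sigma} the limit of $\hat\sigma_j^\pm$ on the circle is a real parallel section of $A$ of length $|c_0|$.

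This section changes sign after one turn around $b_j$. For $m=1$ this holds because $v$ does. For $m=2$ one turn takes $\hat\sigma^+_j$ to $-\hat\sigma_j^-$, and $\hat\sigma_j^+-\hat\sigma_j^-\to0$ by \eqref{eq:model} and \eqref{eq:transport}. So the limit is $c_0a_0$ or $-c_0a_0$. On the circle $T\varrho_j=R$ it is $c_0a_0$ by \eqref{eq:model}. By continuity in the radius it is therefore $c_0a_0$ for every such sequence of circles. A diagonal argument shows that $\sigma_j^\pm-c_0a_0\to0$ at $b_j$.
\end{proof}

\subsection{The degree argument}

At $z=0$ the vectors $v_\pm$ and those of $\A^\bullet$ are fixed by $\iota$, and those of $\A^\circ$ are reversed by it. The form $\inner{\cdot}{\cdot}$ is positive on their real span, so taking real parts with respect to $h$ is injective on this span. Hence it maps $\A^\bullet\oplus\bigoplus\R v_\pm$ and $\A^\circ$ onto the two eigenspaces of $\iota$ in the real fibre at $0$. These eigenspaces are orthogonal.

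For such a vector $x$ let $\tilde x$ be the $D_0$-parallel section along $L$ with initial value $\re x$. Define a bilinear form $F'$ on $\A^\bullet\times\A^\circ$ and a vector $F''=(F''_\pm)\in(\A^\circ)^m$ by
\[
F'(x,y)=\inner{\tilde x}{\tilde y}(z_*),\qquad\inner{F_\pm''}{y}=\pm\inner{\tilde v_\pm}{\tilde y}(z_*)\qquad(y\in\A^\circ).
\]
If $F=(F',F'')$ vanishes, then the involution that $\iota$ induces on the parallel sections is an isometry at $z_*$. Since $h$ is $\iota$-invariant, this means that
\begin{equation}\label{eq:goal}
f(z_*)=f(\bar z_*).
\end{equation}
Keeping the same initial vectors, the same path and the same scalar $\alpha/m$, we can define $F$ for any Higgs field of Hitchin type with an admissible metric. The implication remains valid.

\begin{lemma}\label{lem:F}
Consider a sequence as in Proposition \ref{prop:asymptotics}. For $x\in\A$ let $\tilde x_A$ be defined like $\tilde x$, using $(A,\Phi_\alpha,h_A)$. Then $F'(x,y)\to\inner{\tilde x_A}{\tilde y_A}(i/N)$ and
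\[
\inner{F''_\pm}{y}=\sum_{j\in I}\frac{2\varphi_j(z_*)}{\sin\theta_j}\big(\inner{\sigma_j^\pm}{\tilde y_A}(i/N)+o(1)\big).
\]
\end{lemma}
\begin{proof}
Parametrise $L$ by $w=i\upsilon$ with $0\leq\upsilon\leq\ell$. Parallel sections satisfy $\nabla_\upsilon\tilde x=2(\im\Phi)\tilde x$. By \eqref{eq:split},
\[
\im\Phi=\sum_\pm\pm T(\re v_\pm\otimes W_\pm+W_\pm\otimes\re v_\pm)+\im\Big(\Phi_A\oplus\bigoplus_\pm(\nu_\pm\mp T)\Big),
\]
where $\Phi_A$ is bounded and $\nu_\pm\mp T\to0$. Let $\varphi=\sum\varphi_j(z_*)$ and
\[
\hat\varphi(\upsilon)=\varphi\,\big(e^{-\kappa T(\ell-\upsilon)}+e^{-\kappa T}\big).
\]
Along $L$ the function $\varrho_j$ is convex, with derivative $-\sin\theta_j+o(1)$ at $\upsilon=\ell$. So Proposition \ref{prop:asymptotics} and interior estimates for \eqref{eq:W} give $|W_\pm|+T^{-1}|\nabla W_\pm|\leq C\hat\varphi$.

Hence the terms of the differential equation that mix $V$ and the vectors $\re v_\pm$ are $O(T\hat\varphi)$. We integrate, decreasing $\kappa$ if necessary. This gives $\tilde v_\pm=(1+o(1))\re v_\pm+O(\hat\varphi)$. For $x\in\A$ it shows that $\tilde x$ lies within $O(\hat\varphi)$ of $V$ and converges to $\tilde x_A$. This proves the first statement.

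For the second, $\inner{\tilde v_\pm}{\tilde y}$ vanishes at $\upsilon=0$ and
\[
\frac d{d\upsilon}\inner{\tilde v_\pm}{\tilde y}=4\inner{(\im\Phi)\tilde v_\pm}{\tilde y}=\pm4T(1+o(1))\inner{W_\pm}{\tilde y}+O(\hat\varphi).
\]
We have $\int\hat\varphi\,d\upsilon=o(\varphi)$. The measure $T\varphi_j\,d\upsilon/\varphi_j(z_*)$ converges to a point mass of size $1/(2\sin\theta_j)$ at $\upsilon=\ell$. Inserting the expansion of $W_\pm$ gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first choose $N$. Let $h_A\in\mathcal H(N,c)$. By Proposition \ref{prop:flat}, transport along $L$ is transport along $\gamma_N'$, and transport along $L_j$ is transport along the radius followed by $\gamma_N'$. By Lemma \ref{lem:close} and Proposition \ref{prop:loops}, as $N\to\infty$,
\[
\tilde x_A(i/N)\to H(c,0)x,\qquad\sigma_j^\pm(i/N)\to c_0H(c,\theta_j^\pm)U_{\theta_j^\pm}\xi_{b_j},
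\]
uniformly in $c$ and $h_A$. Let $\eta_j^A\in(\A^\circ)^m$ be the vector whose components represent the functionals $y\mapsto\inner{\sigma_j^\pm}{\tilde y_A}(i/N)$. Then $\eta_j^A\to c_0\eta_j(c)$. So we can fix $N>1/\epsilon$ such that for all $c\in\mathcal B$ and all $h_A\in\mathcal H(N,c)$ the following two statements hold. The form $\inner{\tilde x_A}{\tilde y_A}(i/N)$ is within $\frac12\min_{\partial\mathcal B}|F_0|$ of $F_0(c)$. For $j'\neq j$ we have $\inner{\eta_{j'}(0)}{\eta_j^A}<0$.

Next we choose $T$. We claim that for large $T$, for all $(c,t)\in\mathcal B\times\Sigma$ and for all admissible metrics,
\begin{equation}\label{eq:boundary}
\begin{aligned}
|F'-F_0(c)|&<|F_0(c)|&&\text{if }c\in\partial\mathcal B,\\
\inner{F''}{\eta_j(0)}&<0&&\text{if }t_j=0.
\end{aligned}
\end{equation}
Otherwise one of these inequalities fails along a sequence with $T\to\infty$, and we can apply Lemma \ref{lem:F} to a subsequence. The first inequality then holds eventually, by the choice of $N$. For the second, suppose that $t_j=0$. Some other coordinate of $t$ is at least $1/|I|$, so \eqref{eq:dist} gives $\varphi_j(z_*)\leq Ce^{-\kappa\sqrt T}\varphi$. Hence
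\[
F''=\sum_{j'\neq j}\frac{2\varphi_{j'}(z_*)}{\sin\theta_{j'}}\,\eta_{j'}^A+o(\varphi),
\]
and this has negative inner product with $\eta_j(0)$. The claim follows. We fix such a $T$, so large that $z_*$ is non-real and $|z_*|<\epsilon$ for all $t$.

Finally we apply Lemma \ref{lem:closing} to our family of Higgs fields of Hitchin type, parametrised by $\mathcal B\times\Sigma$. For every $g$ we obtain a continuous map $F^g$ on $\mathcal B\times\Sigma$. As $g\to\infty$ the metrics $h^g_{c,t}$ subconverge to admissible metrics for the original family, by Lemma \ref{lem:bound}. The inequalities \eqref{eq:boundary} are strict, so $F^g$ satisfies them for all large $g$.

The map
\[
(c,t)\mapsto\Big(F_0(c),\ \sum_jt_j\eta_j(0)\Big)
\]
also satisfies \eqref{eq:boundary}. It is a homeomorphism from $\mathcal B\times\Sigma$ onto a neighbourhood of zero. The conditions \eqref{eq:boundary} are convex, so the linear homotopy from this map to $F^g$ has no zeros on the boundary of $\mathcal B\times\Sigma$. Thus $F^g$ has degree $\pm1$ at the origin and vanishes at some $(c,t)$. The corresponding harmonic map is equivariant for a Hitchin representation of $\Gamma_g$, and by \eqref{eq:goal} it satisfies $f(z_*)=f(\bar z_*)$.
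\end{proof}

\end{document}
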